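\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=30mm,right=30mm,bottom=27mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\CC}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\dx}{\partial_x}
\newcommand{\dd}{\partial}
\newcommand{\ld}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\HS}{\mathrm{HS}}
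\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ \textbf{Step #1:}}

\begin{document}

\title[Sharp global well-posedness of SKdV]
{Sharp global well-posedness of the periodic KdV equation
with additive space-time white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the stochastic Korteweg-de Vries equation (SKdV) on the circle,
forced by an additive space-time white noise. Oh, Quastel, and Sosoe
constructed global solutions with white noise initial data. We prove global
well-posedness for all initial data in $H^s$, $-1\le s<-\frac12$, and show
that neither end of this range can be improved. The proof uses Birkhoff
coordinates. We show that the noise moves the KdV actions only by a
square-summable sequence, and that the KdV frequencies are Lipschitz with
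respect to such displacements, even when the actions themselves are unbounded.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main result}

This paper determines the Sobolev spaces in which the stochastic
Korteweg-de Vries equation (SKdV)
\begin{equation}\label{SKdV}
\begin{cases}
\dd_t u+\dx^3u+u\dx u=\phi\xi\\
u|_{t=0}=u_0
\end{cases}
\end{equation}
on $\T=\R/(2\pi\Z)$ is globally well-posed when the forcing is white in space
and time. All functions are real-valued. The noise is $\xi=\dd_tW$, where $W$ is a
cylindrical Wiener process on $L^2(\T)$ with respect to a filtration
$\{\mathcal F_t\}_{t\ge0}$ satisfying the usual conditions. We allow $\phi$ to
be any bounded operator on $L^2(\T)$; space-time white noise is the case
$\phi=\Id$.

De Bouard, Debussche, and Tsutsumi \cite{DDT} solved \eqref{SKdV} locally when
$\phi$ is Hilbert-Schmidt from $L^2$ to $H^s$, $s>-\frac12$, and globally in
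$L^2$ when $\phi$ is Hilbert-Schmidt on $L^2$. See \cite{GOSW} for recent work
on unconditional uniqueness with such noises. For $\phi=\Id$, Oh \cite{Oh}
constructed local solutions in the space $\ft b^s_{p,\infty}$ with norm
\[
\|f\|_{\ft b^s_{p,\infty}}=\sup_{j\ge0}\|\jb n^s\ft f(n)\|_{\ell^p(|n|\sim2^j)},
\]
where $sp<-1$ and $s,p$ are slightly larger than $-\frac12$ and $2$. Oh,
Quastel, and Sosoe \cite[Theorem 1.1]{OQS} proved that these solutions are
global when $u_0$ is a spatial white noise. Their result also covers the zero
datum and shifts of white noise by $L^2$ functions. It rests on knowing the law
of the solution at every time, and they raised the question of general
deterministic data in \cite[Remark 1.7]{OQS}.

For the deterministic equation ($\phi=0$), the Fourier restriction norm method
gives global well-posedness in $H^s(\T)$ for $s\ge-\frac12$
\cite{Bo,KPV,CKSTT}. Using complete integrability, Kappeler and Topalov
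\cite{KT} reached $H^{-1}(\T)$; Killip and Vi\c san \cite{KV} later gave a
different proof. Molinet \cite{Mol} showed that this is optimal. For
$s<-\frac12$, the flow is continuous but not uniformly continuous on bounded
sets, so these results do not control the effect of a forcing. For the damped
equation with a time-independent force in $L^2$, Shan \cite{Shan} recently
constructed $H^{-1}$ trajectories by compactness, without proving their
uniqueness.

Since $u\dx u$ has no meaning for a general $u\in H^{-1}$, we understand
well-posedness as in \cite{KT,KV}, namely as continuous extension of the
classical solution map. By a \emph{pair in $H^s$} we mean $(u_0,\phi)$, where
$u_0$ is an $\mathcal F_0$-measurable (for example, deterministic) element of
$H^s$ and $\phi$ is a bounded operator on $L^2$. We write
$(u_0^N,\phi^N)\to(u_0,\phi)$ in $H^s$ if
\[
u_0^N\to u_0\ \text{ in $H^s$ in probability},\qquad
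(\phi^N)^*\to\phi^*\ \text{ strongly on $L^2$}.
\]
In particular, $\sup_N\|\phi^N\|<\infty$. A pair is \emph{smooth} if
$u_0\in C^\infty$ and $\phi$ is bounded from $L^2$ to $H^\sigma$ for all
$\sigma$. Every pair is the limit of the smooth pairs $(\bP_Nu_0,\bP_N\phi)$,
where $\bP_N$ is the projection onto the frequencies $|n|\le N$. For a smooth
pair, \eqref{SKdV} has a unique global adapted solution that is smooth in $x$.
This is standard: one applies the energy method and the $L^2$, $H^1$, and $H^2$
conservation laws pathwise to $u-\phi W$.

\begin{theorem}\label{THM:1}
Let $-1\le s<-\frac12$. Then \eqref{SKdV} is globally well-posed in $H^s(\T)$
for every bounded operator $\phi$ on $L^2(\T)$, and in particular for
space-time white noise. More precisely, the map $(u_0,\phi)\mapsto u$ extends
uniquely from smooth pairs to all pairs in $H^s$ in such a way that
\begin{itemize}
\item[\textup{(i)}] $u$ is adapted and belongs to $C(\R_+;H^s(\T))$ almost surely\textup;
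\item[\textup{(ii)}] if $(u_0^N,\phi^N)\to(u_0,\phi)$ in $H^s$, then $u^N\to u$
in $C([0,T];H^s(\T))$ in probability, for every $T>0$.
\end{itemize}
Moreover, if $u_0\in H^{-\frac23}(\T)$, then for each $T>0$ there is an almost
surely finite random constant $C_T$ such that
\begin{equation}\label{modes}
\sup_{0\le t\le T}\big||\ft u(n,t)|-|\ft u_0(n)|\big|\le C_T\log(2+|n|),
\qquad n\in\Z.
\end{equation}
\end{theorem}

The solution also has an intrinsic description. It is the only continuous
adapted $H^{-1}$-valued process that satisfies the equation written in Birkhoff
coordinates; see Section~\ref{SEC:5}. Our second result shows that the range of
$s$ is optimal.

\begin{theorem}\label{THM:2}
Let $\phi=\Id$.
\begin{itemize}
\item[\textup{(i)}] For every $u_0\in H^{-1}(\T)$, almost surely
$u(t)\notin H^{-\frac12}(\T)$ for all $t>0$.
\item[\textup{(ii)}] There exist $c>0$, times $t_N\to0$, and deterministic
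smooth data $u_0^N$, tending to $0$ in $H^s(\T)$ for every $s<-1$, such that
$\PP\big(|\ft{u^N}(1,t_N)|\ge c\big)\to1$.
\end{itemize}
\end{theorem}

Thus solutions leave $H^s$ at once if $s\ge-\frac12$, and continuous dependence
fails on every time interval if $s<-1$. In the spaces used in \cite{Oh,OQS},
we obtain the following.

\begin{corollary}\label{COR}
Let $2\le p<\infty$, $-\frac16<s+\frac1p<0$, and $u_0\in\ft b^s_{p,\infty}$.
Then, almost surely, $\sup_{t\le T}\|u(t)\|_{\ft b^s_{p,\infty}}<\infty$ for
all $T>0$. If $u_0$ lies in the closure of $C^\infty$ in $\ft b^s_{p,\infty}$,
then $u\in C(\R_+;\ft b^s_{p,\infty})$ almost surely.
\end{corollary}

Indeed, $\ft b^s_{p,\infty}\subset H^{-2/3}$ by H\"older's inequality, so
\eqref{modes} applies, and the $\ell^p(|n|\sim2^j)$-norm of
$\jb n^s\log(2+|n|)$ tends to $0$ as $j\to\infty$. The local solutions of
\cite{Oh} are constructed as limits of solutions with regularized data and
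noise, so they agree with ours while they exist. Corollary \ref{COR} therefore
excludes blowup in the alternative of \cite[Theorem 3.1]{OQS} for every
initial datum.

\subsection{Outline of the proof}

In Birkhoff coordinates $\{z_n\}$, the KdV flow rotates $z_n$ with a frequency
$\omega_n=(2\pi n)^3-6I_n+\cdots$ that depends only on the actions
$I_\ell=|z_\ell|^2/(2\pi\ell)$. In $H^{-1}$ one knows only that
$\sum I_\ell/\ell<\infty$. Nearby data may therefore have very different
frequencies, and a direct Gronwall argument fails. We get around this by
treating the increment $I(t)-I(0)$ as a second unknown, measured in the much
stronger norm of $\ell^2$. There are three ingredients.

\smallskip\noindent$\bullet$ \textbf{The noise moves the actions in $\ell^2$.}
The symplectic form of KdV puts $L^2$ and $H^{-1}$ in duality. As a result, the
differential of the Birkhoff map is bounded on $L^2$ at every point of
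$H^{-1}$. Together with a trace class bound for the It\^o correction, this shows
that the equation for $I(t)-I(0)$ has $\ell^2$-valued coefficients that are
locally Lipschitz on $H^{-1}$ (Section \ref{SEC:2}).

\smallskip\noindent$\bullet$ \textbf{A bound on the frequencies.}
We prove that $|\dd\omega_n/\dd I_\ell|\les\jb{n-\ell}^{-2}$, with a constant
controlled at the level of $H^{-1}$ (Section \ref{SEC:3}).

\smallskip\noindent$\bullet$ \textbf{Compactness.}
These estimates are uniform on compact subsets of $H^{-1}$. It\^o's formula for
the perturbation determinant keeps solutions in such a set with high
probability (Section~\ref{SEC:4}).

\smallskip
Theorems \ref{THM:1} and \ref{THM:2} are then proved in Sections \ref{SEC:5}
and \ref{SEC:6}. We end the introduction with two remarks.

\begin{remark}
Several ideas come from earlier work. Kuksin and Piatnitski \cite{KuP} wrote a
viscous KdV equation with smooth noise in Birkhoff coordinates. The
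perturbation determinant bounds, and their use for compactness, are due to
\cite{KVZ,KV}. Adapting them to SKdV was suggested in
\cite[Remark 1.7]{OQS}, and they are combined with Birkhoff coordinates for a
deterministic force in \cite{Shan}. The Hessian of the Hamiltonian in the
actions was studied in \cite{BK,KK,KMMT,KM,Hu}. In particular,
$\{\omega_n-(2\pi n)^3\}$ is known to be an analytic $\ell^2$-valued function of
$I$ when $I$ itself lies in $\ell^2$ \cite{KMMT,KM}; we need a bound at
unbounded $I$. Residue formulas of the type \eqref{hess} are familiar in
Whitham theory \cite{Kr}. The use of two adjacent high frequencies in Theorem
\ref{THM:2}\,(ii) comes from deterministic ill-posedness arguments; compare
\cite{Mol}.
\end{remark}

\begin{remark}
The null sets in Theorem \ref{THM:1} may depend on $u_0$. We do not construct
a flow that is almost surely continuous in the data. Nor do we describe the law
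of $u(t)$ for general data; for white noise data it is identified in \cite{OQS}.
\end{remark}

\section{SKdV in Birkhoff coordinates}\label{SEC:2}

The substitution $u(x,t)=-6(2\pi)^{-2}q\big(\frac x{2\pi},\frac t{(2\pi)^3}\big)$
turns \eqref{SKdV} into
\begin{equation}\label{q}
dq=(-\dx^3q+6q\dx q)\,dt+\phi\,dW\qquad\text{on }\R/\Z,
\end{equation}
with a new cylindrical Wiener process and a new bounded operator $\phi$. The
identity becomes a nonzero multiple of the identity. We work with \eqref{q}
from now on.

Let $m(q)$ be the mean of $q$, let $\bP_{\ne0}q=q-m(q)$, and let
$H_0^s=\bP_{\ne0}H^s$. We write $\dx^{-1}$ for the mean-zero antiderivative.
Maps defined on $H_0^{-1}$ are extended to $H^{-1}$ by composition with
$\bP_{\ne0}$. Fr\'echet derivatives are denoted by $D$. We use repeatedly that a
locally Lipschitz map is Lipschitz on compact sets.

\subsection{Review of the Birkhoff map}

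For $q\in H_0^{-1}$, let $\Delta(\ld)$ be the discriminant of $-\dx^2+q$. The
zeros of $\Delta^2-4$ are the periodic and antiperiodic eigenvalues
$\ld_0<\ld_1^-\le\ld_1^+<\ld_2^-\le\cdots$. They depend continuously on $q$, and
$\ld_n^\pm=\pi^2n^2+o(n)$. The zeros of $\Delta'=\dd_\ld\Delta$ are simple, and
they consist of one point $c_n$ in each interval $[\ld_n^-,\ld_n^+]$. On the gaps
$G_0=(-\infty,\ld_0)$ and $G_n=(\ld_n^-,\ld_n^+)$, set
$y=\operatorname{arccosh}(|\Delta|/2)$. The actions are
\begin{equation}\label{action}
I_n=\frac1\pi\oint_{\Gamma_n}\frac{\ld\Delta'}{\sqrt{\Delta^2-4}}\,d\ld
=\frac2\pi\int_{G_n}y\,d\ld,\qquad n\ge1,
\end{equation}
where $\Gamma_n$ is a counterclockwise circuit around $[\ld_n^-,\ld_n^+]$ and the
root has the appropriate sign. We set $\|I\|_*=\sum_{n\ge1}|I_n|/n$.

The following theorem is due to Kappeler, M\"ohr, P\"oschel, Serier, and Topalov
\cite{KP,KMT,KST,KT}. It is collected, together with the facts above, in
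\cite[Sections 1 and 2]{KM}. Our $z_n$ is $\sqrt{2\pi|n|}$ times the coordinate
used there.

\begin{theorem}\label{THM:B}
There is a map $B(q)=\sum_{n\ne0}z_n(q)e^{2\pi inx}$ with the following
properties.
\begin{itemize}
\item[\textup{(i)}] For every $s\ge-1$, $B$ is a real analytic diffeomorphism
of $H_0^s$. Moreover, $B(0)=0$, $DB(0)=\Id$, and $|z_n|^2=2\pi nI_n$ for $n\ge1$.
\item[\textup{(ii)}] The $z_n$ have the same Gardner brackets
$\{F,G\}=\int\nabla F\,\dx\nabla G\,dx$ as the Fourier coefficients $\ft q(n)$.
\item[\textup{(iii)}] On $H_0^1$, we have
$\mathcal P:=\frac12\int q^2=\sum_{n\ge1}2\pi nI_n$, and
$\mathcal E:=\int(\frac12(\dx q)^2+q^3)$ is a real analytic function of the
actions. Each frequency $\omega_n=\dd\mathcal E/\dd I_n$ extends to a
$\|\cdot\|_*$-continuous function on $\{I\ge0:\|I\|_*<\infty\}$, and
$\omega_n(0)=(2\pi n)^3$.
\end{itemize}
\end{theorem}

In particular, $\|B(q)\|_{H^{-1}}^2\sim\|I(q)\|_*$. By (ii) and (iii), for smooth
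$q$ and $n\ge1$,
\begin{equation}\label{conj}
Dz_n(q)[-\dx^3q+6q\dx q]=i\varpi_n(q)z_n(q),\qquad
\varpi_n(q):=\omega_n(I(q))+12\pi n\,m(q).
\end{equation}

\subsection{Derivatives in the directions of the noise}

\begin{lemma}\label{LEM:L2}
For $q\in H_0^{-1}$, the operator $DB(q)$ is bounded on $L_0^2$, and
$q\mapsto DB(q)$ is real analytic from $H_0^{-1}$ to $\mathcal L(L_0^2)$.
\end{lemma}

\begin{proof}
Let $A=DB(q)$, an invertible operator on $H_0^{-1}$, and let $A^t$ be its
transpose on $H_0^1$. For a mean-zero trigonometric polynomial $h$, the gradient
of $\jb{B(\cdot),h}$ at $q$ is $A^th$. Thus Theorem \ref{THM:B}\,(ii) says that
$\jb{A^tg,\dx A^th}=\jb{g,\dx h}$ for all such $g,h$. Hence
$A\dx A^th=\dx h$, that is,
\[
A^th=\dx^{-1}A^{-1}\dx h .
\]
Since $\dx:L_0^2\to H_0^{-1}$ is an isomorphism, $\dx^{-1}A^{-1}\dx$ is bounded
on $L_0^2$ and analytic in $q$. Its adjoint is the restriction of $A$ to $L_0^2$.
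\end{proof}

\begin{lemma}\label{LEM:Taylor}
For $q\in H_0^{-1}$, write $B(q)=q-\bP_{\ne0}(\dx^{-1}q)^2+\mathcal R(q)$. Then
$\|\mathcal R(q)\|_{H^{-1}}\les\|q\|_{H^{-1}}^3$ near the origin. If $q$ belongs
to a compact set $K\subset H_0^{-1}$, then
$\|\mathcal R(q)\|_{L^2}\le C_K\|q\|_{H^{-2/3}}^3$.
\end{lemma}

\begin{proof}
For a mean-zero trigonometric polynomial $f$, write
\[
\tfrac12D^2z_n(0)[f,f]=\sum_{n_1,n_2}a_n(n_1,n_2)\ft f(n_1)\ft f(n_2)
\]
with $a_n$ symmetric. Insert $q=m+\eps f$ in \eqref{conj} and compare terms of
order $\eps^2$. The terms containing $m$ show that $a_n(n_1,n_2)=0$ unless
$n_1+n_2=n$. In that case, the remaining terms give
$(2\pi)^3(n^3-n_1^3-n_2^3)a_n=6\pi n$, so $a_n=(4\pi^2n_1n_2)^{-1}$. The
quadratic part of $B$ is therefore $-\bP_{\ne0}(\dx^{-1}q)^2$, and
\[
\mathcal R(q)=\frac12\int_0^1(1-t)^2D^3B(tq)[q,q,q]\,dt.
\]
This gives the first bound. By Lemma \ref{LEM:L2}, for $q\in K$ and $0\le t\le1$,
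\[
\|D^3B(tq)[f_1,f_2,f_3]\|_{L^2}\le C_K\|f_1\|_{L^2}\|f_2\|_{H^{-1}}\|f_3\|_{H^{-1}}.
\]
Split $q$ into dyadic pieces $q_M$ and put $\alpha_M=\|q_M\|_{H^{-2/3}}$. By
symmetry, we may place the lowest frequency in $L^2$. Young's inequality gives
\[
\|\mathcal R(q)\|_{L^2}\les\sum_{M_1}\alpha_{M_1}
\Big(\sum_{M_2\ge M_1}(M_1/M_2)^{\frac13}\alpha_{M_2}\Big)^2
\les\|\alpha\|_{\ell^2}^3.\qedhere
\]
\end{proof}

Next, let $q\in H_0^{-1}$, $r=\dx^{-1}q$, $\ld=k^2$, and $\nu=\max(1,|k|)$. The
equation $-\psi''+q\psi=\ld\psi$ is a first order system for
$(\psi,(\psi'-r\psi)/\nu)$ with coefficient matrix
\begin{equation}\label{system}
\begin{pmatrix}0&\nu\\-\ld/\nu&0\end{pmatrix}
+\begin{pmatrix}r&0\\-r^2/\nu&-r\end{pmatrix}.
\end{equation}
Let $Y_q(x,x')$, $x,x'\in[0,1]$, be its propagator, so that
$\Delta=\tr Y_q(1,0)$.

\begin{lemma}\label{LEM:Y}
If $\|q\|_{H^{-1}}$, $\|\wt q\|_{H^{-1}}$, and $|\im k|$ are at most $R$, then
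\[
\|Y_q\|_{L^\infty}\le C_R,\qquad
\|Y_q-Y_{\wt q}\|_{L^\infty}\le C_R\|q-\wt q\|_{H^{-1}}.
\]
Moreover, $\|Y_q-Y_0\|_{L^\infty}\to0$ as $k\to\infty$ in this strip, uniformly
for $q$ in compact subsets of $H_0^{-1}$.
\end{lemma}

\begin{proof}
The free propagator $Y_0$ is bounded in the strip. As an element of $L^1$, the
second matrix in \eqref{system} is bounded and Lipschitz in $r$ on bounded
subsets of $L^2$. Gronwall's inequality gives the two bounds. For smooth $q$,
the system for $(\psi,\psi'/\nu)$ is an $O(\nu^{-1})$ perturbation of the free
one, so $Y_q-Y_0=O(\nu^{-1})$. The last claim follows by density and the
Lipschitz bound.
\end{proof}

Let $L_n(q)$ be the operator on $L^2$ defined by $\jb{L_n(q)f,g}=D^2I_n(q)[f,g]$,
and let $\|\cdot\|_1$ denote the trace norm. The next lemma is proved in
Appendix \ref{SEC:A}.

\begin{lemma}\label{LEM:trace}
Let $K\subset H^{-1}$ be compact. For $q,\wt q\in K$ and $n\ge1$,
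\[
\|L_n(q)\|_1\le C_K\frac{\log(n+1)}n,\qquad
\|L_n(q)-L_n(\wt q)\|_1\le C_K\frac{\log(n+1)}n\|q-\wt q\|_{H^{-1}}.
\]
Moreover, $\pi n\tr L_n(q)\to1$ as $n\to\infty$, uniformly on $K$.
\end{lemma}

\subsection{The stochastic equations}

Let $\{e_j\}$ be an orthonormal basis of $L^2$, and define
\begin{align*}
\sigma(q,\phi)&=DB(q)\phi\in\HS(L^2;H_0^{-1}),&
b(q,\phi)&=\tfrac12\textstyle\sum_jD^2B(q)[\phi e_j,\phi e_j]\in H_0^{-1},\\
\Sigma(q,\phi)&=DI(q)\phi\in\HS(L^2;\ell^2),&
\beta(q,\phi)&=\big\{\tfrac12\tr(\phi^*L_n(q)\phi)\big\}_{n\ge1}\in\ell^2.
\end{align*}

\begin{lemma}\label{LEM:coef}
These four maps take values in the indicated spaces. On a compact set
$K\subset H^{-1}$, they are bounded and Lipschitz in $q$, uniformly for bounded
$\|\phi\|$. If $(\phi^N)^*\to\phi^*$ strongly, then their values at $(q,\phi^N)$
converge to their values at $(q,\phi)$, uniformly for $q\in K$.
\end{lemma}

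\begin{proof}
The embedding $L^2\subset H^{-1}$ is Hilbert-Schmidt, so the bounds for $\sigma$
and $b$ follow from the analyticity of $B$. Next,
\begin{equation}\label{DI}
DI_n(q)[f]=\re\Big(\frac{\overline{z_n(q)}}{\pi n}\,Dz_n(q)[f]\Big).
\end{equation}
Thus $DI(q)$ is the composition of $DB(q):L^2\to L^2$ with an operator from $L^2$
to $\ell^2$ which is linear in $B(q)$ and has Hilbert-Schmidt norm
$\les\|B(q)\|_{H^{-1}}$. Lemma \ref{LEM:L2} gives the bounds for $\Sigma$. Lemma
\ref{LEM:trace} gives those for $\beta$, since $\log(n+1)/n\in\ell^2$.

For any Hilbert-Schmidt operator $A$ defined on $L^2$, we have
$\|A(\phi^N-\phi)\|_{\HS}\to0$. This proves convergence for fixed $q$. (For
$\beta$, factor $L_n(q)$ into two Hilbert-Schmidt operators and use dominated
convergence in $n$.) The Lipschitz bounds make the convergence uniform on $K$.
\end{proof}

We call a continuous adapted $H^{-1}$-valued process $q$ a \emph{Birkhoff
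solution} for the pair $(q_0,\phi)$ if $q(0)=q_0$,
$m(q(t))=m(q_0)+\jb{W(t),\phi^*1}$, and, for every $n\ge1$, the process
$z_n(t)=z_n(q(t))$ satisfies
\begin{equation}\label{zn}
dz_n=i\varpi_n(q)z_n\,dt+Dz_n(q)[\phi\,dW]
+\tfrac12\textstyle\sum_jD^2z_n(q)[\phi e_j,\phi e_j]\,dt.
\end{equation}
By It\^o's formula and \eqref{conj}, smooth solutions of \eqref{q} are Birkhoff
solutions.

Given a Birkhoff solution, set $\varphi_n(t)=\int_0^t\varpi_n(q)\,dt'$, and let
$U(t)$ be the Fourier multiplier with symbol $e^{\pm i\varphi_n(t)}$ at the
frequencies $\pm n$. It is an isometry of $H_0^{-1}$. It\^o's formula for
$e^{-i\varphi_n}z_n$ and $|z_n|^2$ yields
\begin{align}
a(t):=U(t)^{-1}B(q(t))&=B(q_0)+\int_0^tU^{-1}\sigma(q,\phi)\,dW
+\int_0^tU^{-1}b(q,\phi)\,dt',\label{a}\\
J(t):=I(q(t))-I(q_0)&=\int_0^t\Sigma(q,\phi)\,dW+\int_0^t\beta(q,\phi)\,dt'.
\label{J}
\end{align}
By Lemma \ref{LEM:coef}, these identities hold in $H_0^{-1}$ and $\ell^2$,
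respectively.

\section{Lipschitz bound on the frequencies}\label{SEC:3}

This section is deterministic. Its goal is the following estimate.

\begin{proposition}\label{PROP:freq}
Let $K\subset H_0^{-1}$ be either compact or a sufficiently small ball centered
at the origin. If $I$ and $\wt I$ are the actions of two elements of $K$, then
\begin{equation}\label{freq}
|\omega_n(I)-\omega_n(\wt I)|\le C_K\sum_{\ell\ge1}
\frac{|I_\ell-\wt I_\ell|}{\jb{n-\ell}^2},\qquad n\ge1.
\end{equation}
\end{proposition}

We work with finite-gap potentials. For $I\in(0,\infty)^N$, let $q_I$ be the
potential with $z_n=\sqrt{2\pi nI_n}$ for $1\le n\le N$ and $z_n=0$ for $n>N$.
It is smooth and depends analytically on $I$, and its open bounded gaps are
$G_1,\dots,G_N$. We write $\dd_n=\dd/\dd I_n$, and a prime denotes $\dd_\ld$.
Unless stated otherwise, indices run from $1$ to $N$.

\subsection{A formula for the Hessian}

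We recall the classical properties of the quasimomentum $\theta$ of $q_I$; see
\cite{MO,KK,KM}. It is holomorphic on
$\mathcal D=\CC\setminus\bigcup_{j=0}^N\overline{G_j}$, it satisfies
$2\cos\theta=\Delta$, and $\theta(\ld\pm i0)=\pi j\pm iy(\ld)$ on $G_j$. Moreover,
\[
\theta'=\frac{\prod_j(\ld-c_j)}{2S(\ld)},\qquad
S(\ld)^2=(\ld-\ld_0)\prod_j(\ld-\ld_j^-)(\ld-\ld_j^+),
\]
where $S$ is holomorphic on $\mathcal D$ and changes sign across each gap. Near
infinity, $\theta$ is a convergent odd Laurent series in $k=\sqrt\ld$, depending
analytically on $I$:
\begin{equation}\label{exp}
\theta=k-\frac{\mathcal P}{4k^3}-\frac{\mathcal E}{16k^5}+O(k^{-7}).
\end{equation}
Define an $N\times N$ matrix by
\[
M_{j\ell}=\frac2\pi\int_{G_\ell}\frac{y'(\ld)}{c_j-\ld}\,d\ld .
\]
The integral converges also for $j=\ell$, because $y'(c_j)=0$.

\begin{lemma}\label{LEM:hess}
The matrix $M$ is invertible. With $\rho=M^{-1}$ and $w_j=\sum_nI_n\rho_{nj}$,
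\begin{equation}\label{hess}
\dd_n\dd_\ell\mathcal E=-48\sum_jw_j\,y''(c_j)^2\rho_{nj}\rho_{\ell j}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\dd_n\theta=\theta'R_n$, where $R_n=\dd_n\Delta/\Delta'$ is meromorphic
on $\CC$ with at most simple poles at the points $c_j$. For $j>N$, we have
$\Delta(c_j)=\pm2$ identically in $I$. Hence $\dd_n\Delta$ vanishes at $c_j$, and
this pole is absent. By \eqref{exp}, $R_n=O(\ld^{-1})$ at infinity. Thus
\[
R_n(\ld)=\sum_j\frac{\rho_{nj}}{c_j-\ld}
\]
for some numbers $\rho_{nj}$. By \eqref{action},
\begin{equation}\label{period}
\oint_{\Gamma_\ell}\theta\,d\ld=-i\pi I_\ell.
\end{equation}
Differentiating gives $\delta_{n\ell}=\frac2\pi\int_{G_\ell}y'R_n\,d\ld$, that
is, $\rho M=\Id$.

Now set
\[
v=\ld+\sum_nI_nR_n=\ld+\sum_j\frac{w_j}{c_j-\ld},\qquad
Q(\ld)=\int_{\ld_0}^\ld\theta'v .
\]
The integrand is a polynomial divided by $S$. Integration by parts gives
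$\frac2\pi\int_{G_j}y'v=-I_j+I_j=0$. Therefore $Q$ is single-valued on
$\mathcal D$ and takes the same value $Q_j$ at both ends of $G_j$. The boundary
values of $Q-Q_j$ on the two sides of $G_j$ are opposite, so $(Q-Q_j)/S$ extends
holomorphically across $\overline{G_j}$. The same holds for $j=0$, with $Q_0=0$.

Let $f=\dd_n\dd_\ell\theta$, $g=\theta'R_nR_\ell$, and $h=f-g'$. Since
$f=(\theta'R_\ell)'R_n+\theta'\dd_\ell R_n$, we have
\[
h=\theta'\,(\dd_\ell R_n-R_\ell R_n').
\]
Thus $Sh$ is rational, with finite poles only at $c_1,\dots,c_N$. It follows that
$Qh$ is holomorphic across $\overline{G_0}$, and that $(Q-Q_j)h$ is meromorphic
near $\overline{G_j}$ with no pole other than $c_j$. Also,
$\oint_{\Gamma_j}h\,d\ld=0$, because \eqref{period} is linear in $I$ and $g$ is
single-valued.

At infinity, $Q=\frac13k^3+O(k)$ and $g'=O(k^{-7})$. Since $\mathcal P$ is linear
in $I$, \eqref{exp} gives
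$Qh=-\dd_n\dd_\ell\mathcal E/(48\ld)+O(\ld^{-2})$. Deforming a large circle into
the contours $\Gamma_j$, we obtain
\[
-\frac1{48}\dd_n\dd_\ell\mathcal E
=\sum_j\operatorname*{Res}_{\ld=c_j}(Q-Q_j)(f-g').
\]
To compute a residue, continue each function from the upper half-plane to a
neighborhood of $c_j$. There $Q$ and $f$ are holomorphic, while $g$ has at most a
simple pole, with residue $\theta''(c_j)\rho_{nj}\rho_{\ell j}$. The $j$th term
is therefore
\[
\operatorname*{Res}_{\ld=c_j}Q'g=Q'(c_j)\,\theta''(c_j)\rho_{nj}\rho_{\ell j}.
\]
Since $Q'(c_j)=-w_j\theta''(c_j)$ and $\theta''=iy''$, this proves \eqref{hess}.
\end{proof}

\subsection{Estimates independent of the number of gaps}

In the next two lemmas we assume
\begin{equation}\label{R}
\|q_I\|_{H^{-1}}+\|I\|_*\le R.
\end{equation}
Implicit constants depend on $R$ but not on $N$.

\begin{lemma}\label{LEM:geom}
We have $y(\ld)\ge\sqrt{\ld_0-\ld}$ on $G_0$, and
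\[
c_j-\ld_0\les j^2,\qquad\dist(G_j,G_\ell)\ges|j^2-\ell^2|,\qquad
I_j\,y''(c_j)^2\les j^{-3}.
\]
\end{lemma}

\begin{proof}
For periodic or antiperiodic $\psi$,
\[
\Big|\int q_I|\psi|^2\Big|\le2\|\dx^{-1}q_I\|_{L^2}\|\psi\|_{L^\infty}\|\dx\psi\|_{L^2}
\le\tfrac12\|\dx\psi\|_{L^2}^2+C_R\|\psi\|_{L^2}^2 .
\]
By the min-max principle, $|\ld_0|\les1$ and $\ld_j^+-\ld_0\les j^2$. Write
$\ld=\ld_0+\zeta^2$ and $F(\zeta)=\Delta(\ld_0+\zeta^2)$. By Lemma \ref{LEM:Y},
$F$ is bounded on $|\im\zeta|\le1$, so $F_\zeta$ and $F_{\zeta\zeta}$ are bounded
on $\R$. Since $F$ changes by $4$ across each spectral band, each band has length
$\ges1$ in the variable $\zeta\ge0$. Hence $\zeta\sim j$ on $G_j$, and the
$\zeta$-distance from $G_j$ to $G_\ell$ is $\ges|j-\ell|$. This proves the first
two displayed bounds.

We next use a comparison argument from the Marchenko--Ostrovskii theory
\cite{MO}. The Lyapunov exponent $\Lambda(\zeta)=|\im\theta(\ld_0+\zeta^2)|$ is
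continuous and nonnegative on $\CC$. It is harmonic wherever $\ld$ is outside the
bands, it equals $y$ on the gaps, and $\Lambda=|\im\zeta|+o(1)$ at infinity. The
maximum principle in the upper half-plane gives $\Lambda\ge\im\zeta$, which is
the claim on $G_0$.

Let $(\zeta_-,\zeta_+)\subset\R_+$ correspond to $G_j$. The maximum principle in
$(\CC\setminus\R)\cup(\zeta_-,\zeta_+)$ gives
$\Lambda\ge\re\sqrt{(\zeta-\zeta_-)(\zeta_+-\zeta)}$. Thus
$\zeta_+-\zeta_-\le2h_j$, where $h_j=y(c_j)=\max_{G_j}y$. It follows that
$|G_j|\les jh_j$ and $I_j\les jh_j^2$. Finally, differentiating
$2\cosh y=|\Delta|$ twice at the critical point $c_j$ gives
\[
2\sinh(h_j)|y''(c_j)|=|\Delta''(c_j)|=\frac{|F_{\zeta\zeta}|}{4\zeta^2}\les j^{-2}.
\]
Since $h_j\le\sinh h_j$, the last bound follows.
\end{proof}

\begin{lemma}\label{LEM:rho}
We have $0\le\rho_{nj}\les j\jb{n-j}^{-2}$ and $0\le w_j\les jI_j$.
\end{lemma}

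\begin{proof}
Put $\eps_\ell=I_\ell/\ell$, so that $\sum\eps_\ell\le R$. For $j\ne\ell$,
integration by parts and Lemma \ref{LEM:geom} give
\begin{equation}\label{off}
0\le-M_{j\ell}=\frac2\pi\int_{G_\ell}\frac{y\,d\ld}{(c_j-\ld)^2}
\les\frac{I_\ell}{(j^2-\ell^2)^2}\le\frac{\eps_\ell}{j|j-\ell|^2}.
\end{equation}
The function $\theta'/(c_j-\ld)$ is holomorphic on $\mathcal D$ and is
$O(|\ld|^{-3/2})$ at infinity. By Cauchy's theorem,
$\sum_{\ell=0}^N\int_{G_\ell}y'/(c_j-\ld)\,d\ld=0$. Integrating by parts on
$G_0$, we get
\begin{equation}\label{row}
\sum_{\ell=1}^NM_{j\ell}=\frac2\pi\int_{G_0}\frac{y\,d\ld}{(c_j-\ld)^2}
\ge\frac2\pi\int_0^\infty\frac{\sqrt t\,dt}{(c_j-\ld_0+t)^2}
=\frac1{\sqrt{c_j-\ld_0}}\ges\frac1j .
\end{equation}
By \eqref{off}, the off-diagonal entries in row $j$ have total size $\les1/j$.
Thus $M_{jj}\ges1/j$, and $M=\operatorname{diag}(M_{jj})(\Id-A)$, where
\[
A_{jj}=0,\qquad0\le A_{j\ell}\les\frac{\eps_\ell}{|j-\ell|^2},\qquad
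\sum_\ell A_{j\ell}\le\gamma
\]
for some $\gamma=\gamma(R)<1$. Hence $\rho_{nj}=M_{jj}^{-1}\sum_{d\ge0}(A^d)_{nj}$,
and the row sums of $A^d$ are at most $\gamma^d$. This settles the case $n=j$. If
$n\ne j$, any path of $d$ steps from $n$ to $j$ contains a step of length at least
$|n-j|/d$. Summing over the position $i$ of that step,
\[
(A^d)_{nj}\les\sum_{i=1}^d\sum_{\ell,\ell'}(A^{i-1})_{n\ell}\,
\frac{d^2\eps_{\ell'}}{|n-j|^2}\,(A^{d-i})_{\ell'j}
\le\frac{R\,d^3\gamma^{d-1}}{|n-j|^2}.
\]
Summing in $d$ proves the bound on $\rho$.

Since $n\les j\jb{n-j}$, this bound gives $0\le w_j\les j^2$. We improve it by
using $\sum_\ell w_\ell M_{\ell j}=I_j$ and \eqref{off}:
\[
w_jM_{jj}=I_j+\sum_{\ell\ne j}w_\ell|M_{\ell j}|
\les I_j\Big(1+\sum_{\ell\ne j}\frac{\ell^2}{(\ell^2-j^2)^2}\Big)\les I_j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:freq}]
Under \eqref{R}, Lemmas \ref{LEM:geom} and \ref{LEM:rho} give
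$w_jy''(c_j)^2\les j^{-2}$. Hence, by \eqref{hess},
\begin{equation}\label{hess2}
|\dd_\ell\omega_n|\les\sum_j\jb{n-j}^{-2}\jb{\ell-j}^{-2}\les\jb{n-\ell}^{-2}.
\end{equation}
Now let $I,\wt I$ be as in the proposition. For $N\ge n$, small $\eps>0$, and
$0\le t\le1$, consider
\[
I^t=\big\{(1-t)I_\ell+t\wt I_\ell+\eps2^{-\ell}\big\}_{\ell\le N}.
\]
If $K$ is compact, then all the distributions $B(q_{I^t})$ lie in a fixed
compact subset of $H_0^{-1}$, because they are bounded and have uniformly small
tails. If $K$ is a small ball, they lie in a small ball. In both cases, continuity
of $B^{-1}$ gives \eqref{R} with $R=R(K)$. Integrate \eqref{hess2} along $I^t$,
and let $\eps\to0$ and $N\to\infty$, using the continuity in Theorem
\ref{THM:B}\,(iii).
\end{proof}

\section{Probabilistic compactness bound}\label{SEC:4}

We call a family of continuous $H^{-1}$-valued processes \emph{confined} if, for
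all $T,\eps>0$, there is a compact set $K\subset H^{-1}$ in which each process
stays during $[0,T]$ with probability at least $1-\eps$. By tightness, a single
process is confined. So is any sequence that converges in probability in
$C([0,T];H^{-1})$ for all $T$.

\begin{proposition}\label{PROP:conf}
If a sequence of smooth pairs $(q_0^N,\phi^N)$ converges in $H^{-1}$, then the
corresponding solutions of \eqref{q} form a confined family.
\end{proposition}

\begin{proof}
For $\kappa\ge2$, set
\[
\|q\|_\kappa^2=\sum_{n\in\Z}\frac{|\ft q(n)|^2}{\kappa^2+n^2},\qquad
A_\kappa(q)=(\kappa^2-\dx^2)^{-\frac12}q\,(\kappa^2-\dx^2)^{-\frac12},
\]
and $F_\kappa(q)=\kappa\sum_{j\ge2}\frac{(-1)^j}j\tr A_\kappa(q)^j$. We use two
facts from \cite[Section 2]{KVZ}. First,
$\kappa\|A_\kappa(q)\|_{\HS}^2\sim\|q\|_\kappa^2$. Second, $F_\kappa$ is conserved
by small smooth solutions of KdV, that is,
\begin{equation}\label{cons}
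DF_\kappa(q)[-\dx^3q+6q\dx q]=0.
\end{equation}
By analyticity along rays, \eqref{cons} holds for all smooth $q$ with
$\|A_\kappa(q)\|_{\HS}<1$. Summing the series, we find an absolute constant
$\kappa_0$ such that, uniformly for $\kappa\ge\kappa_0$ and $\|q\|_\kappa\le2$,
\[
F_\kappa(q)\sim\|q\|_\kappa^2,\qquad|DF_\kappa(q)[f]|\les\|f\|_\kappa,\qquad
|D^2F_\kappa(q)[f,f]|\les\|f\|_\kappa^2.
\]
Note also that $\sum_j\|\phi e_j\|_\kappa^2\les\|\phi\|^2/\kappa$.

Let $q$ be a smooth solution and $0<\delta\le1$. On the event
$\{\|q_0\|_\kappa<\delta\}$, apply It\^o's formula to $F_\kappa(q)$, stopped when
$\|q\|_\kappa$ reaches $\delta$. By \eqref{cons}, the only drift is the It\^o
correction, which is $O(\|\phi\|^2/\kappa)$. Taking expectations and using Markov's
inequality, also for the event $\{\|q_0\|_\kappa\ge\delta\}$, we obtain
\begin{equation}\label{apriori}
\PP\Big(\sup_{t\le T}\|q(t)\|_\kappa\ge\delta\Big)
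\les\delta^{-2}\Big(\E\big[\min(1,\|q_0\|_\kappa^2)\big]+\frac{T\|\phi\|^2}\kappa\Big).
\end{equation}
For the pairs $(q_0^N,\phi^N)$, the right-hand side tends to $0$ as
$\kappa\to\infty$, uniformly in $N$, since the laws of the $q_0^N$ are tight in
$H^{-1}$. Choose $\kappa_j\to\infty$ such that the probability in \eqref{apriori}
with $\delta=2^{-j}$ and $\kappa=\kappa_j$ is at most $2^{-j}\eps$ for all $N$. The
set
\[
K=\{q:\|q\|_{\kappa_j}\le2^{-j}\text{ for all }j\ge1\}
\]
is closed and bounded in $H^{-1}$ and has uniformly small Fourier tails. It is
therefore compact, and it has the required property.
\end{proof}

\section{Approximation argument}\label{SEC:5}

We first compare two sequences of solutions, then bound the individual
coordinates, and finally prove Theorem \ref{THM:1}.

\begin{proposition}\label{PROP:stab}
Let $\{q^N\}$ and $\{\wt q^N\}$ be confined sequences of Birkhoff solutions whose
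pairs converge in $H^{-1}$ to the same pair $(q_0,\phi)$. Then
$q^N-\wt q^N\to0$ in $C([0,T];H^{-1})$ in probability, for every $T>0$.
\end{proposition}

\begin{proof}
Fix $T,\eps>0$ and a compact set $K$ that works for both sequences. We drop the
superscript $N$, and put a tilde on the quantities associated with $\wt q$. Let
$\Omega_0=\{q(0),\wt q(0)\in K\}\in\mathcal F_0$, and let $\tau$ be the minimum of
$T$ and the first time either process leaves $K$. All estimates below are made on
$\Omega_0$. Constants are independent of $N$, and $o(1)$ refers to $N\to\infty$,
uniformly in $t\le T$. Set
\[
\mathcal G(t)=\E\Big[\mathbf 1_{\Omega_0}\sup_{t'\le t\wedge\tau}
\|q(t')-\wt q(t')\|_{H^{-1}}^2\Big],\qquad
X(t)=\mathbf 1_{\Omega_0}\sup_{t'\le t\wedge\tau}\|J(t')-\wt J(t')\|_{\ell^2}.
\]

\step1 (Actions.) From \eqref{J}, Doob's inequality, and Lemma \ref{LEM:coef},
\begin{equation}\label{X}
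\E[X(t)^2]\les\int_0^t\mathcal G(t')\,dt'+o(1).
\end{equation}

\step2 (Phases.) Insert the decomposition
\[
I(q)-I(\wt q)=(J-\wt J)+\big(I(q(0))-I(\wt q(0))\big)
\]
into \eqref{freq}. We use the Cauchy-Schwarz inequality for the first term and
$\jb{n-\ell}^{-2}\les n/\ell$ for the second. For $t\le\tau$, this gives
\[
|\varphi_n(t)-\wt\varphi_n(t)|\les X(t)+n\eta_N,
\]
where
\[
\eta_N=\|I(q(0))-I(\wt q(0))\|_*+\sup_{t\le T}|m(q(t))-m(\wt q(t))|
\]
tends to $0$ in probability. Let $\chi_N$ be the Fourier multiplier with symbol
$\min(1,|n|\eta_N)$. For $v$ in $H_0^{-1}$ or in $\HS(L^2;H_0^{-1})$, we then have
\begin{equation}\label{U}
\|(U(t)^{\pm1}-\wt U(t)^{\pm1})v\|\les X(t)\|v\|+\|\chi_Nv\|,\qquad t\le\tau.
\end{equation}
The supremum of $\|\chi_Nv\|$ over a compact set of $v$'s is bounded and tends to
$0$ in probability, hence in mean square. We use this for the compact sets $B(K)$,
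$\sigma(K,\phi)$, and $b(K,\phi)$.

\step3 (Coordinates.) Subtract the two equations \eqref{a}. By Lemma
\ref{LEM:coef}, replacing both noise operators by $\phi$ costs $o(1)$ in mean
square. Write
\[
U^{-1}\sigma(q,\phi)-\wt U^{-1}\sigma(\wt q,\phi)
=U^{-1}\big(\sigma(q,\phi)-\sigma(\wt q,\phi)\big)+(U^{-1}-\wt U^{-1})\sigma(\wt q,\phi),
\]
and similarly for $b$. Doob's inequality, Lemma \ref{LEM:coef}, and \eqref{U} give
\[
\E\Big[\mathbf 1_{\Omega_0}\sup_{t'\le t\wedge\tau}\|a-\wt a\|_{H^{-1}}^2\Big]
\les\int_0^t\mathcal G(t')\,dt'+\E[X(t)^2]+o(1).
\]
The map $B^{-1}$ is Lipschitz on $B(K)$, and $U,\wt U$ are commuting isometries.
Hence, up to time $\tau$,
\[
\|q-\wt q\|_{H^{-1}}\les\|a-\wt a\|_{H^{-1}}+\|(U-\wt U)B(\wt q)\|_{H^{-1}}
+\min(1,\eta_N).
\]
Using \eqref{U} again and then \eqref{X}, we arrive at
$\mathcal G(t)\les\int_0^t\mathcal G(t')\,dt'+o(1)$. By Gronwall's inequality,
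$\mathcal G(T)\to0$. Since $\PP(\Omega_0\cap\{\tau=T\})\ge1-2\eps$ and $\eps$ is
arbitrary, the proposition follows.
\end{proof}

\begin{lemma}\label{LEM:modes}
Let $T>0$. For a confined family of Birkhoff solutions with uniformly bounded
$\|\phi\|$, the random variables
\[
\Xi=\sup_{n\ge1}\,\sup_{t\le T}\frac{\big||z_n(t)|-|z_n(0)|\big|}{\log(n+1)}
\]
are bounded in probability.
\end{lemma}

\begin{proof}
We may stop each process when it leaves a fixed compact set. Apply It\^o's formula
to $\jb{z_n}=(1+2\pi nI_n)^{1/2}$, using \eqref{J} and \eqref{DI}. The martingale
part is
\[
\mathcal M_n(t)=\int_0^t\jb{z_n}^{-1}\re\big(\overline{z_n}\,Dz_n(q)[\phi\,dW]\big).
\]
By Lemma \ref{LEM:L2}, its quadratic variation grows at a rate bounded uniformly
in $n$. The drift is $\pi n\beta_n/\jb{z_n}+O(1)$, which is $O(\log(n+1))$ by Lemma
\ref{LEM:trace}. The exponential martingale inequality gives
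\[
\sum_{n\ge1}\PP\Big(\sup_{t\le T}|\mathcal M_n(t)|>R\log(n+1)\Big)
\le2\sum_{n\ge1}e^{-cR^2\log^2(n+1)},
\]
which tends to $0$ as $R\to\infty$. Finally, $0\le\jb{z_n}-|z_n|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
First let $s=-1$. Take smooth pairs converging to $(q_0,\phi)$. By Proposition
\ref{PROP:conf}, we may apply Proposition \ref{PROP:stab} to any two subsequences of
the corresponding solutions. These solutions are therefore Cauchy in probability in
$C([0,T];H^{-1})$ for every $T$. Their limit $q$ is continuous and adapted. By the
same propositions, it does not depend on the approximating sequence.

Lemma \ref{LEM:coef} and the continuity of $\varpi_n$ allow us to pass to the limit
in \eqref{zn}, so $q$ is a Birkhoff solution. It is the only one for this pair, by
Proposition \ref{PROP:stab} applied to constant sequences.

Now let arbitrary pairs $(q_0^N,\phi^N)$ converge to $(q_0,\phi)$. Choose
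$M_N\to\infty$ such that the smooth solution for $(\bP_{M_N}q_0^N,\bP_{M_N}\phi^N)$
is within $1/N$ of $q^N$ in $C([0,N];H^{-1})$ with probability at least $1-1/N$.
These smooth pairs also converge to $(q_0,\phi)$, so $q^N\to q$. This proves (i)
and (ii) for $s=-1$. For any $s$, uniqueness of the extension follows from the
density of smooth pairs.

Next let $-1<s<-\frac12$. By Theorem \ref{THM:B}\,(i), $B(q_0)\in H_0^s$. We have
\begin{equation}\label{dom}
\sup_{t\le T}|z_n(t)|\le|z_n(0)|+\Xi\log(n+1),
\end{equation}
and $n^s\log(n+1)\in\ell^2$. Hence $B(q)\in C([0,T];H_0^s)$ by dominated
convergence. If the pairs converge in $H^s$, then $B(q_0^N)\to B(q_0)$ in $H^s$ in
probability, and $\{q^N\}$ is confined by the case $s=-1$. By \eqref{dom} and Lemma
\ref{LEM:modes}, the high-frequency tails of $B(q^N)$ in $C([0,T];H_0^s)$ are small
in probability, uniformly in $N$. Thus $B(q^N)\to B(q)$ in this space in
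probability. Applying the continuous map $B^{-1}:H_0^s\to H_0^s$ and restoring the
mean proves (i) and (ii).

Finally, if $q_0\in H^{-2/3}$, then almost surely $q([0,T])$ is compact in
$H^{-2/3}$. By Lemma \ref{LEM:Taylor}, $|z_n(t)-\ft q(n,t)|$ is bounded uniformly in
$n\ge1$ and $t\le T$; here we use that the Fourier coefficients of
$(\dx^{-1}\bP_{\ne0}q)^2$ are $O(\|q\|_{H^{-1}}^2)$. Together with Lemma
\ref{LEM:modes} and the continuity of the mean, this gives \eqref{modes}.
\end{proof}

\section{Optimality of the range}\label{SEC:6}

In this section, $\phi$ is a nonzero multiple of the identity.

\begin{proof}[Proof of Theorem \ref{THM:2}\,\textup{(i)}]
Let $K\subset H^{-1}$ be compact, and let $\tau$ be the minimum of $T$ and the exit
time from $K$. By \eqref{J} and the last claim of Lemma \ref{LEM:trace},
\[
\sum_{n\le N}I_n(q(t))\ge\mathcal N_N(t)+t(c\log N-C_K),\qquad t\le\tau,
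\]
where $c>0$ and $\mathcal N_N(t)=\sum_{n\le N}\int_0^tDI_n(q)[\phi\,dW]$. By
\eqref{DI}, the Cauchy-Schwarz inequality, and Lemma \ref{LEM:L2},
\[
\sum_{n\ge1}|DI_n(q)[f]|\les\|B(q)\|_{H^{-1}}\|DB(q)f\|_{L^2}\le C_K\|f\|_{L^2},
\qquad q\in K.
\]
Hence $\E\sup_{t\le\tau}|\mathcal N_N(t)|^2$ is bounded in $N$. By Fatou's lemma,
$\liminf_N\sup_{t\le\tau}|\mathcal N_N(t)|$ is almost surely finite. Thus, almost
surely,
\[
\|B(q(t))\|_{H^{-1/2}}^2\sim\sum_nI_n(q(t))=\infty\qquad\text{for all }0<t\le\tau.
\]
By Theorem \ref{THM:B}\,(i), $q(t)\notin H^{-1/2}$ for these $t$. Since $q$ is
confined and $T$ is arbitrary, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:2}\,\textup{(ii)}]
Let $\eta>0$ be small and independent of $N$. Set
\[
r_0^N=2\eta\big(\cos(2\pi Nx)+\cos(2\pi(N+1)x)\big),\qquad q_0^N=\dx r_0^N,
\]
and define $t_N\sim N^{-2}$ by $(2\pi)^3((N+1)^3-N^3)t_N=\pi$. Then
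$\|q_0^N\|_{H^{-1}}\sim\eta$, and $q_0^N\to0$ in $H^s$ for $s<-1$. Let $q^N$ be the
solution and $r^N=\dx^{-1}\bP_{\ne0}q^N(t_N)$. Below, $o(1)$ denotes a quantity
tending to $0$ in probability as $N\to\infty$.

The coefficients $\sigma$ and $b$ are bounded while $B(q^N)$ stays in a small fixed
ball, and $\|B(q^N)\|_{H^{-1}}=\|a\|_{H^{-1}}$. Stopping \eqref{a} at the exit time
from this ball, we find, for small $\eta$,
\begin{equation}\label{short}
\sup_{t\le t_N}\|B(q^N(t))-U(t)B(q_0^N)\|_{H^{-1}}=o(1).
\end{equation}
Also, $\sup_{t\le t_N}|m(q^N(t))|=o(1)$. On a small ball, Proposition
\ref{PROP:freq} with $\wt I=0$ gives $|\omega_n-(2\pi n)^3|\les n$. Since
$Nt_N\to0$, we conclude that
\[
\varphi_n(t_N)=(2\pi n)^3t_N+o(1),\qquad n\in\{1,N,N+1\}.
\]
Near the origin, $B$ and $B^{-1}$ differ from the identity by quadratic errors.
Hence \eqref{short} yields
\[
\|r^N-e^{-t_N\dx^3}r_0^N\|_{L^2}\le C\eta^2+o(1),\qquad z_1(t_N)=z_1(0)+o(1).
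\]
At frequency $1$, the Fourier coefficient of $(r_0^N)^2$ is $2\eta^2$. By the choice
of $t_N$, that of $(e^{-t_N\dx^3}r_0^N)^2$ is $-2\eta^2$. Lemma \ref{LEM:Taylor} at
time $0$ gives $z_1(0)=-2\eta^2+O(\eta^3)$. At time $t_N$, it gives
\[
\ft{q^N}(1,t_N)=z_1(t_N)+\ft{(r^N)^2}(1)+O(\eta^3)+o(1)=-4\eta^2+O(\eta^3)+o(1).
\]
It remains to fix $\eta$ sufficiently small.
\end{proof}

\appendix

\section{Trace class bound on the Hessians of the actions}\label{SEC:A}

\begin{proof}[Proof of Lemma \ref{LEM:trace}]
It suffices to prove the two bounds on a small ball around an arbitrary
$q_*\in H_0^{-1}$, with radius independent of $n$. By analyticity of $B$, the
functions $z_n/n$ and their first three derivatives are bounded on such a ball,
uniformly in $n$. Since $I_n=\frac n{2\pi}|z_n/n|^2$, the multilinear forms $D^2I_n$
and $D^3I_n$ have norm $O(n)$ on $H^{-1}$. For any Fourier projection $\Pi$, it
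follows that
\begin{equation}\label{high}
\|\Pi L_n(q)\Pi\|_1\les n\|\Pi\|_{\HS(L^2;H^{-1})}^2,
\end{equation}
together with the corresponding Lipschitz bound. Taking $\Pi=\Id$ handles any finite
set of $n$. For $\Pi=\Id-\bP_{n^2}$, the right-hand side of \eqref{high} is $O(1/n)$.
Since $L_n$ is self-adjoint, it remains to estimate $\bP_{n^2}L_n$ for large $n$.

Let $\Gamma_n=\{k^2:|k-\pi n|=1\}$. This contour has length $\sim n$, and
$\nu\sim n$ on it. If the ball is small and $n$ is large, Lemma \ref{LEM:Y} shows that
$\Delta$ is close to $2\cos k$ on $\Gamma_n$, so that $|\Delta^2-4|\ges1$ there. At
$q_*$, the only eigenvalues enclosed by $\Gamma_n$ are $\ld_n^\pm$. By continuity, this
remains true on the ball. Differentiating \eqref{action} and integrating by parts in
$\ld$, we get $DI_n=-\frac1\pi\oint_{\Gamma_n}(\Delta^2-4)^{-1/2}D\Delta\,d\ld$. Hence
\begin{equation}\label{D2I}
D^2I_n[f,f]=-\frac1\pi\oint_{\Gamma_n}\bigg(\frac{D^2\Delta[f,f]}{(\Delta^2-4)^{1/2}}
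-\frac{\Delta\,(D\Delta[f])^2}{(\Delta^2-4)^{3/2}}\bigg)d\ld .
\end{equation}
Let $E=\big(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\big)$ and $f\in L_0^2$. If we
replace $q$ by $q+f$ and keep the unknowns $(\psi,(\psi'-r\psi)/\nu)$, then
$\nu^{-1}fE$ is added to \eqref{system}. Duhamel's formula gives
\begin{align*}
D\Delta[f]&=\frac1\nu\int_0^1\tr\big(Y_q(1,x)EY_q(x,0)\big)f(x)\,dx,\\
D^2\Delta[f,f]&=\frac2{\nu^2}\iint_{0<x'<x<1}
\tr\big(Y_q(1,x)EY_q(x,x')EY_q(x',0)\big)f(x)f(x')\,dx'dx.
\end{align*}
Inserting these in \eqref{D2I}, we obtain $L_n=\bP_{\ne0}\wt L_n\bP_{\ne0}$, where
$\wt L_n$ has a continuous symmetric kernel on $[0,1]^2$.

Let $Vf(x)=\int_0^xf$ be the Volterra operator. Note that
$Y_q(x,x')=Y_q(x,0)Y_q(0,x')$ and that $V+V^*$ has kernel $1$. Hence $\wt L_n$ is the
integral over $\Gamma_n$ of $\nu^{-2}$ times a sum of a fixed number of operators
$g_1Vg_2$ and $g_1V^*g_2$. By Lemma \ref{LEM:Y}, the functions $g_1,g_2$ are bounded in
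$L^\infty$ and are Lipschitz in $q$ with values in $L^\infty$, uniformly in $n$ and
$\ld\in\Gamma_n$. The $j$th singular value of $V$ is $O(1/j)$, and $\bP_{n^2}$ has rank
$2n^2+1$. Therefore
\[
\|\bP_{n^2}g_1Vg_2\|_1\les\|g_1\|_{L^\infty}\|g_2\|_{L^\infty}\log(n+1),
\]
and the same holds for $V^*$. Integration over $\Gamma_n$ gives
$\|\bP_{n^2}L_n\|_1\les\log(n+1)/n$ and the corresponding Lipschitz bound. This proves
the two estimates.

Finally, $\wt L_n$ differs from $L_n$ by an operator of finite rank, so it is trace
class. Since its kernel is continuous,
\[
\tr L_n=\int_0^1\wt L_n(x,x)\,dx-\int_0^1\!\!\int_0^1\wt L_n(x,x')\,dx\,dx'.
\]
Apply the last claim of Lemma \ref{LEM:Y} on the compact connected set
$\{t\bP_{\ne0}q:q\in K,\ 0\le t\le1\}$. By \eqref{D2I}, the kernels of $\wt L_n(q)$ and
$\wt L_n(0)$ differ by $o(1/n)$ in $L^\infty$, uniformly for $q\in K$. At the origin,
$D^2I_n(0)[f,f]=|\ft f(n)|^2/(\pi n)$, so $\tr L_n(0)=1/(\pi n)$. This proves the last
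claim.
\end{proof}

\end{document}
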